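# How rare are maximal real complete intersection curves?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider random real curves cut out by $n-1$ divisors of degree $d$ in a real projective variety of dimension $n\ge2$. We prove that such a curve is maximal with probability at most $\exp(-cd^{2n})$. The exponent $2n$ is optimal in every dimension: in projective space, a lower bound $\exp(-Cd^{2n})$ holds when $d$ is a power of two. Curves that miss the Harnack–Klein bound by at most $k\le cd^{n-1}/\log d$ components have probability at most $\exp(-cd^{2n}/(k+1))$. The upper bounds come from a deterministic theorem saying that the equations of a nearly maximal curve are extremely degenerate. For instance, integer equations of a maximal curve must have a coefficient with at least $cd^n$ digits.

## 1. Introduction

This paper concerns the probability that a real complete intersection curve has as many real components as its genus allows. This probability is known to decay quickly with the degree, and we look for its true rate of decay. We first describe the complex curves, then their real loci.

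### 1.1. Complex complete intersection curves

Let $X$ be a connected smooth projective variety of dimension $n\ge2$, and put $m=n-1$. Fix ample line bundles $L_1,\dots,L_m$ and write $V=L_1^d\oplus\dots\oplus L_m^d$. If $s\in H^0(X,V)$ vanishes transversally, its zero locus $Z_s$ is a smooth connected curve. It has degree $O(d^{n-1})$ in a fixed embedding of $X$, and genus

$$g=\tfrac12\,L_1\cdots L_m\cdot(L_1+\dots+L_m)\,d^n+O(d^{n-1}).$$

### 1.2. Real complete intersection curves

Assume that $X$, the bundles and $s$ are real, and denote the real structure of $X$ by $c_X$. By the Harnack–Klein inequality, the *defect*

$$\operatorname{def}(s)=g+1-b_0(\mathbf RZ_s)$$

is non-negative. The curve is *maximal* when its defect is zero, that is, when the Smith–Thom inequality is an equality. Whenever we write $\operatorname{def}(s)$, the section is understood to be real and to vanish transversally.

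### 1.3. Probability measure

Give each $L_i$ a smooth real Hermitian metric with positive curvature $\omega_i$. Let $\mu_d$ be the probability measure on $\mathbf RH^0(X,V)$ with density proportional to $\exp(-\|s\|^2_{L^2})$, where

$$\|s\|_{L^2}^2=\sum_i\int_X|s_i|^2\,\frac{\omega_i^n}{n!}.$$

When $X=\mathbf P^n$ and each $L_i$ is $\mathcal O(1)$ with the Fubini–Study metric, this is the *Kostlan measure*.

### 1.4. Statements of the main results

**Theorem 1.1.** *There is $c>0$ such that, for all large $d$ and every integer $0\le k\le cd^{n-1}/\log d$,*

$$\mu_d\{\operatorname{def}(s)\le k\}\le\exp\Big(-\frac{c\,d^{2n}}{k+1}\Big).$$

**Theorem 1.2.** *For the Kostlan measure on $\mathbf P^n$, $n\ge2$, there are $c,C>0$ such that, for every large power of two $d$,*

$$\exp(-Cd^{2n})\le\mu_d\{Z_s\text{ is maximal}\}\le\exp(-cd^{2n}).$$

Rarefaction was discovered by Gayet and Welschinger [9]. For curves on a surface, they bounded the probability of having defect at most $ad$ by $O(e^{-cd})$. Bayraktar and Karaca [3] treated sub-Gaussian coefficients on surfaces, with a sharper rate. Diatta and Lerario [7], Breiding, Keneshlou and Lerario [5], and Ancona [1, 2] reached higher dimensions through low degree approximation.

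The closest result to ours is [2], which covers every codimension. For curves it bounds the probability of defect at most $ad^{n-1}$ by $O(e^{-c\sqrt d\log d})$, and by $O(e^{-cd})$ for analytic metrics. Theorem 1.1 asks for a defect smaller by a logarithmic factor. For maximal curves it replaces $d$ by the optimal $d^{2n}$.

The mechanism is deterministic. Let $\lambda_s(x)$ be the least singular value of $\nabla s(x):T_xX\to V_x$, where $\nabla$ is the Chern connection, and put

$$\rho_s(x)=|s(x)|+\lambda_s(x).$$

This function vanishes exactly at the non-transverse zeros of $s$. We write $\|\cdot\|$ for the supremum norm on $X$.

**Theorem 1.3.** *There is $c>0$ such that the following holds for large $d$. Suppose that $\operatorname{def}(s)=k\le cd^{n-1}/\log d$.*

1. *At some point of $X$ we have $\rho_s\le\exp(-cd^n/(k+1))\,\|s\|$.*
2. *If $X=\mathbf P^n$ and the $s_i$ are forms of degree $d$ with integer coefficients, then some coefficient has absolute value at least $\exp(cd^n/(k+1))$.*

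**Remark 1.4.** Changing the scalar product by a factor between $e^{-Cd}$ and $e^{Cd}$ changes the Gaussian measure of a cone by a factor at most $e^{C'd^{n+1}}$. Theorem 1.2 therefore also holds for independent standard Gaussian coefficients, and for the $L^2$ product on the real sphere.

**Remark 1.5.** We prove optimality only for $k=0$, in projective space and along powers of two. A general $X$ may carry no maximal curve in these linear systems [9, §4.2]. We make no claim about complete intersections of dimension greater than one.

### 1.5. Idea of the proofs

Call $s$ regular at level $T$ if $\rho_s\ge e^{-T}|\sigma|$ for a section $\sigma$ of norm one and of degree much smaller than $d$. The upper bound has three parts.

- A section that is not regular is almost singular at about $d^n$ points that impose independent conditions. This has probability at most $e^{-cTd^n}$.
- If $s$ is regular, one cannot separate $Z_s$ by removing the set where a low degree multiple of $\sigma$ is much smaller than $e^{-T}$. This is a quantitative form of the Lefschetz connectedness theorem.
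- If the defect $k$ satisfies $(k+1)T\ll d^n$, then such a separating section exists.

That $Z_s\setminus\mathbf RZ_s$ has small genus is also the starting point of [9]. We exploit it through the conformal test functions of Hersch, Yang–Yau and Korevaar [10, 14, 12], and through an estimate in the spirit of the theory of widths [8]. The connectedness theorem uses Hörmander's Koszul complex method [11].

The lower bound iterates the doubling construction that goes back to Wiman [13]. We double alternately in two directions, which keeps the coefficients as small as Theorem 1.3 allows. The existence of maximal complete intersections was announced by Itenberg and Viro (see [4, §6]), but we do not use it.

### 1.6. Organization of the paper

Section 2 estimates the measure of the non-regular sections. Section 3 contains the connectedness theorem, and Section 4 deduces that regular sections have large defect. Section 5 constructs maximal curves. The three theorems are proved in Section 6.

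## 2. Regular sections and their measure

### 2.1. Conventions

Fix a real projective embedding of $X$. Let $H=\mathcal O_X(1)$, and use the Fubini–Study metrics on $X$ and $H$. Constants $c,C>0$ depend only on the fixed data and may change from line to line. We fix $\varepsilon>0$, small enough in terms of these data.

In Sections 2–4, $d$ is large and $T\ge d\log d$. In particular, $e^{Cd}\le e^T$ for each fixed $C$.

Let $f$ be a holomorphic section of $V$, or of $H^\ell$ with $\ell\le d$. Cauchy's estimates on balls of radius $1/d$ give

$$\|\nabla^jf\|\le C_jd^j\|f\|,\qquad c\|f\|_{L^2}\le\|f\|\le Cd^n\|f\|_{L^2}.\tag{2.1}$$

For sections of powers of $H$ of degree at most $d$, we also have

$$\|ff'\|\ge e^{-Cd}\|f\|\,\|f'\|.\tag{2.2}$$

Indeed, the mean of $\log|f|$ is at least $\log\|f\|-Cd$, by the $L^1$ compactness of normalized $\omega_{FS}$-plurisubharmonic functions.

**Definition 2.1.** A section $s$ of $V$ is *$T$-regular* if $\|s\|\le e^d$ and there is $\sigma\in H^0(X,H^\ell)$, with $0\le\ell\le\varepsilon d$ and $\|\sigma\|=1$, such that $\rho_s\ge e^{-T}|\sigma|$ on $X$.

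### 2.2. Almost singular points

**Lemma 2.2.** *Let $t$ be a real section of $H^\ell$, $\ell\le\varepsilon d$, of norm one and vanishing on a finite set $S$. Let $t(x)\ne0$. If $x$ is real, put $y=1$ and $\theta=n+1$. Otherwise put $y=\min(1,\operatorname{dist}(x,c_Xx))$ and $\theta=2n+2$.*

*Conditionally on the $1$-jets of $s$ on $S$, the probability that $|j^1_xs|\le e^{2d}$ and $\rho_s(x)\le\delta$ is at most*

$$\Big(\frac{e^d}{y\,|t(x)|}\Big)^C\delta^\theta .$$

*Proof.* We use real jets if $x$ is real, and complex jets otherwise.

Every unit $1$-jet of $H^3$ at $x$ comes from a real section of norm at most $Cy^{-3}$. For real $x$ this is clear. Otherwise, take a unit linear form $z$ vanishing at $c_Xx$ with $|z(x)|\ge cy$. Realize the jet by $z^2z'$ with $z'$ linear, and add the conjugate section, whose $1$-jet at $x$ is zero.

Since $\varepsilon$ is small, $L_i^d\otimes H^{-2\ell-3}$ is a product of $O(d)$ bundles from a fixed finite list of globally generated real bundles. It therefore has a real section $f_i$ with $\|f_i\|\le1$ and $|f_i(x)|\ge e^{-Cd}$.

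Multiply the above sections of $H^3$ by $t^2f_i$. This shows that $j^1_x$, restricted to the real sections of $V$ with zero $1$-jets on $S$, has a right inverse of norm at most $(e^d/(y|t(x)|))^C$. The projection of $s$ to this subspace is Gaussian and independent of the jets on $S$. The conditional density of $j_x^1s$ thus has a bound of the same form.

If $\rho_s(x)\le\delta$, then the $m$ values $s_i(x)$ have modulus at most $\delta$. Moreover, one row of the $m\times n$ matrix $\nabla s(x)$ lies within $C\delta$ of the span of the others. Among jets of norm at most $e^{2d}$, these conditions define a set of volume at most $e^{Cd}\delta^\theta$. ∎

**Proposition 2.3.** *For $d\log d\le T\le d^n$, the sections that are not $T$-regular have measure at most $e^{-cTd^n}$.*

*Proof.* By (2.1), the event $\|s\|>e^d$ has probability at most $\exp(-e^d)$, which is negligible.

Let $2\le a\le K-2$ be integers to be fixed below. Put $\ell=\lfloor\varepsilon d/K\rfloor$ and $M=\lfloor\frac12\dim H^0(X,H^\ell)\rfloor$. For each set $S$ of fewer than $M$ points, choose a real section $t_S$ of $H^\ell$, of norm one, that vanishes on $S$. For each positive integer $q$, fix an $e^{-aq}$-net of $\mathbf RX$ with at most $Ce^{naq}$ points and an $e^{-Kq}$-net of $X$ with at most $Ce^{2nKq}$ points.

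Suppose that $\|s\|\le e^d$ and that $s$ is not $T$-regular. For any $S$, there is then a point $x$ with $\rho_s(x)<e^{-T}|t_S(x)|^K$. Define $q$ by

$$e^{-q-1}<e^{-T/K}|t_S(x)|\le e^{-q}.$$

Then $q>T/K-1\ge d$, $|t_S(x)|\ge e^{-q}$ and $\rho_s(x)\le e^{-Kq}$.

If $\operatorname{dist}(x,c_Xx)\le e^{-aq}$, the midpoint of $x$ and $c_Xx$ is real, and we move $x$ to the first net. Otherwise we move it to the second. By (2.1), we obtain a point $x'$ with $|t_S(x')|\ge e^{-q}/2$ and $|j^1_{x'}s|\le e^{2d}$ such that one of the following holds:

- $x'$ is in the first net and $\rho_s(x')\le e^{(3-a)q}$;
- $x'$ is in the second net, $\operatorname{dist}(x',c_Xx')\ge e^{-aq}/2$ and $\rho_s(x')\le e^{(3-K)q}$.

Fix $S$ and $q$, and condition on the jets on $S$. By Lemma 2.2, the probabilities of these two events, summed over $x'$, are at most $e^{(C_1-a)q}$ and $e^{(C_1a-2K)q}$ respectively. Here $C_1$ is independent of $a$ and $K$. Choose $a$, and then $K$, so that both are at most $e^{-2q}$. The sum over all $(q,x')$ is then at most $e^{-T/K}$.

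Start with $S=\emptyset$ and repeat this $M$ times, adding $x'$ to $S$ each time. Each event depends only on the jet at the new point. Summing over all sequences of choices bounds the probability by $e^{-MT/K}$, and $M\ge cd^n$. ∎

## 3. A quantitative connectedness theorem

In this section $s$ is $T$-regular, $\sigma$ is as in Definition 2.1, and $Z=Z_s$. Put

$$\ell=\lfloor\varepsilon d\rfloor,\qquad W=H^0(X,H^\ell).$$

We consider sections $\tau=\sigma t$ with $t\in W$ and $\|t\|\le1$. They satisfy $\rho_s\ge e^{-T}|\tau|$. By (2.1), the derivatives of $s$ and $\tau$ of any fixed order are bounded by $e^T$.

### 3.1. Local structure and a maximum principle

**Lemma 3.1.**

1. *There is a continuous map $\pi:\{\tau\ne0,\ |s|\le e^{-10T}|\tau|^2\}\to Z$ that fixes the points of $Z$ and satisfies $|\tau\circ\pi|\ge|\tau|/2$.*
2. *Let $x\in Z$ with $\sigma(x)\ne0$. There is a holomorphic $2$-bi-Lipschitz embedding into $Z$ of the disc of radius $e^{-3T}|\sigma(x)|$, centred at $x$, whose image contains $Z\cap B(x,e^{-4T}|\sigma(x)|)$.*

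*Proof.* Let $x$ lie in the domain of (1). On the ball $B(x,e^{-3T}|\tau(x)|)$ we have $\lambda_s\ge\frac12e^{-T}|\tau(x)|$ and $|\tau|\ge\frac12|\tau(x)|$. Off $Z$, the gradient of $|s|$ has norm at least $\lambda_s$. The descending gradient trajectory of $|s|^2$ from $x$ therefore has length at most $2e^{-9T}|\tau(x)|$. It stays in the ball and converges to a point of $Z$, locally uniformly in $x$. This defines $\pi$.

For (2), we have $\lambda_s(x)\ge e^{-T}|\sigma(x)|$, while the second derivatives of $s$ are at most $e^T$. By the implicit function theorem, $Z$ is a graph of slope $O(e^{-T})$ over its tangent line at the stated scale. ∎

**Lemma 3.2.** *There is $\varepsilon_0>0$, independent of $\varepsilon$, with the following property. If $f\in H^0(X,H^j)$ with $j\le\varepsilon_0d$, and $0<\gamma\le1$, then at some point of $X$ we have $|s|\le\gamma$ and $|f|\ge\gamma e^{-d}\|f\|$.*

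*Proof.* We may assume $f\ne0$. Take a maximum point of $|f|/\max(|s|,\gamma)$. The maximum is at least $e^{-d}\|f\|$, so it suffices to show that $|s|\le\gamma$ there.

Suppose not. Since $m<n$, there is a unit tangent vector $v$ with $\nabla_vs=0$. In this direction, the Levi form of $\log|s|^2$ is given by the curvature of $V$ alone and is at most $-cd$. That of $\log|f|^2$ is at least $-Cj$. For small $\varepsilon_0$, the function $\log(|f|/|s|)$ thus has a positive Levi direction at a local maximum, which is impossible. ∎

**Corollary 3.3.** *Every $t\in W$ satisfies $\max_Z|\sigma t|\ge e^{-8T}\|t\|$.*

*Proof.* Let $\|t\|=1$. Apply Lemma 3.2 with $f=\tau^4$ and $\gamma=e^{-24T}$. By (2.2), we get a point where $|\tau|\ge e^{-7T}$ and $|s|\le e^{-24T}$. Now apply $\pi$. ∎

### 3.2. Connectedness

**Proposition 3.4.** *There is a constant $A\ge11$ such that any two points $p,p'\in Z$ where $|\tau|\ge e^{-10T}$ lie in the same connected component of $Z\cap\{|\tau|\ge e^{-AT}\}$.*

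*Proof.* Suppose not, and put $\gamma=2e^{-AT}$. The constants below are independent of $A$. The compact set $Z\cap\{|\tau|\ge\gamma/2\}$ splits into two disjoint closed sets containing $p$ and $p'$. Pulling back by $\pi$ gives a splitting into closed sets

$$\Omega=\{|\tau|\ge\gamma,\ |s|\le e^{-10T}|\tau|^2\}=\Omega_1\sqcup\Omega_2,\qquad p\in\Omega_1,\ p'\in\Omega_2 .$$

*Step 1: an almost closed form.* On the algebra $\bigoplus A^{0,q}(X,\Lambda^jV^*)$, let $\mathbb D=\bar\partial+\iota_s$, where $\iota_s$ is contraction with $s$. This is an odd derivation of square zero. Off $Z$, put

$$\beta=\langle\cdot,s\rangle/|s|^2,\qquad\theta=\beta\,(1+\bar\partial\beta)^{-1}.$$

Since $\mathbb D\beta=1+\bar\partial\beta$, we have $\mathbb D\theta=1$.

Fix a smooth function $\chi_0$ with values in $[0,1]$, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. On $\{\tau\ne0\}$ define

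$$\chi=\chi_0\Big(\frac{e^{20T}|s|^2}{|\tau|^4}\Big),\qquad\psi=1-\chi_0\Big(\frac{|\tau|^2}{8\gamma^2}\Big),$$

$$\Theta=1-\mathbb D\big((1-\chi)\theta\big)=\chi+\bar\partial\chi\wedge\theta .$$

Then $\mathbb D\Theta=0$, and $\psi\Theta$ is supported in the interior of $\Omega$. The derivatives of $\psi$ and $\Theta$ of order at most $n+2$ are bounded by $(e^T/|\tau|)^b$, for an integer $b$ depending only on $n$.

Put $\nu=2b+n+3$, and let $E$ be the power of $H$ of which $\tau^\nu$ is a section. Define $\xi=\tau^\nu\psi\Theta$ on $\Omega_1$ and $\xi=0$ elsewhere. This is a smooth form $\xi=\sum_{j=0}^m\xi_j$, with $\xi_j\in A^{0,j}(E\otimes\Lambda^jV^*)$.

Let $\|\cdot\|_*$ be the Sobolev norm with $n+1$ covariant derivatives in $L^2$. It controls the supremum norm up to a factor $d^C$. Since $\mathbb D\xi$ is supported in $\{|\tau|\le2\gamma\}$, the choice of $\nu$ gives

$$\|\xi\|_*\le e^{CT},\qquad\|\mathbb D\xi\|_*\le e^{CT}\gamma.\tag{3.1}$$

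*Step 2: a holomorphic approximation.* Let $1\le j\le m$. As $\varepsilon$ is small, $E\otimes\Lambda^jV^*$ is a sum of line bundles of curvature at most $-cd$. Since $j<n$, Serre duality and the Bochner–Kodaira–Nakano inequality [6, Ch. VII] give

$$\|\alpha\|^2_{L^2}\le\|\bar\partial\alpha\|^2_{L^2}+\|\bar\partial^*\alpha\|^2_{L^2}$$

for $(0,j)$-forms with values in this bundle. The Hodge decomposition therefore reads $\alpha=\bar\partial v+r$, with

$$\|v\|_*\le d^C(\|\alpha\|_*+\|\bar\partial\alpha\|_*),\qquad\|r\|_*\le d^C\|\bar\partial\alpha\|_*.\tag{3.2}$$

Here we used elliptic regularity for $\bar\partial+\bar\partial^*$. Its constants are polynomial in $d$: in unitary frames induced by fixed frames of $L_i$ and $H$, this operator has a fixed principal part and coefficients that are $O(d)$ in every $C^k$ norm.

For $j=0$, the bundle $E\otimes K_X^{-1}$ has curvature at least $cd$. Hörmander's estimate then gives $\alpha=f+r$, with $f$ holomorphic and the same bound for $r$.

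Suppose that the top component of $\xi$ is $\xi_j$, with $j\ge1$. Then $\bar\partial\xi_j$ is a component of $\mathbb D\xi$. Write $\xi_j=\bar\partial v+r$ as in (3.2), and replace $\xi$ by $\xi-\mathbb Dv-r$. This removes $\xi_j$, subtracts $\iota_sv$ from $\xi_{j-1}$, and subtracts $\bar\partial\xi_j+\iota_sr$ from $\mathbb D\xi$. Thus (3.1) persists with a larger $C$.

Do this for $j=m,\dots,1$, and then use the case $j=0$. We obtain $f\in H^0(X,E)$ such that the original component $\xi_0=\tau^\nu\psi\chi\mathbf 1_{\Omega_1}$ satisfies

$$|f-\xi_0|\le e^{CT}(|s|+\gamma)\quad\text{on }X.\tag{3.3}$$

*Step 3: the contradiction.* Put $f'=\tau^\nu-f$. The product $\xi_0(\tau^\nu-\xi_0)$ vanishes unless $|\tau|\le2\gamma$ or $|\tau|^2\le2e^{10T}|s|$. Hence (3.3) gives $|ff'|\le e^{CT}(|s|+\gamma)$ on $X$. Applying Lemma 3.2 to $(ff')^2$, we get

$$\|ff'\|^2\le e^{CT}\gamma .$$

On the other hand, (3.3) shows that $|f(p)|$ and $|f'(p')|$ are at least $e^{-10\nu T}-e^{CT}\gamma$. For large $A$, (2.2) then gives $\|ff'\|\ge e^{-(20\nu+1)T}$. These two bounds are incompatible when $A$ is large. ∎

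## 4. Separating sections and the defect

The aim of this section is the following deterministic result.

**Proposition 4.1.** *There is $c_1\in(0,1)$ such that every real, transverse, $T$-regular section satisfies $\operatorname{def}(s)+1>c_1d^n/T$.*

We keep the notation of Section 3 and put $k=\operatorname{def}(s)$. We may assume $(k+1)T\le d^n$. Let $M=\dim W$, so that $cd^n\le M\le Cd^n$ and $k+1=o(M)$.

### 4.1. A harmonic function of small energy

Let $(t_i)$ be a basis of $W$, and choose $x_1,\dots,x_M\in Z$ maximizing $|\det(\sigma t_i(x_j))|$. The maximum is positive by Corollary 3.3. Cramer's rule gives $\max_Z|\sigma t|\le M\max_j|\sigma t(x_j)|$, so

$$\max_j|\sigma t(x_j)|\ge e^{-9T}\|t\|\qquad(t\in W).\tag{4.1}$$

Apply this to a section vanishing at all the points but one. We get $|\sigma(x_j)|\ge e^{-9T}$ and $\operatorname{dist}(x_i,x_j)\ge e^{-10T}$ for $i\ne j$. Let $\Delta_j\subset Z$ be the disc of radius $e^{-13T}$ in the chart of Lemma 3.1(2) at $x_j$. These discs are disjoint.

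The next lemma is the only place where the defect enters.

**Lemma 4.2.** *There are disjoint sets $S_0,S_1\subset\{1,\dots,M\}$, each with at least $M/500$ elements, and a continuous function $u$ on $Z$ with the following properties. For $i=0,1$ and $j\in S_i$, it equals $i$ on $\frac12\Delta_j$. It is harmonic off these discs. Its Dirichlet energy $\kappa$ is at most $C(k+1)$.*

*Proof.* Cut $Z$ along $\mathbf RZ$ and fill each boundary circle with a disc. The resulting closed Riemann surface has at most two components and Euler characteristic $4-2k$, so its total genus is at most $k$. By Riemann–Roch, it carries a meromorphic function $\Phi$ of total degree at most $k+2$, non-constant on each component.

Let $\mathfrak m_j$ be the uniform probability measure on $\Delta_j$, and let $\mathfrak m=\sum\mathfrak m_j$. The measure $\Phi_*\mathfrak m+(\Phi\circ c_X)_*\mathfrak m$ on $\mathbf C$ has mass $2M$ and no atoms. Let $\varrho\in(0,\infty)$ be the supremum of the radii for which every disc has mass at most $M/200$.

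Some disc of radius $2\varrho$ has mass greater than $M/200$. The concentric disc of radius $4\varrho$ is covered by $100$ discs of radius less than $\varrho$, so its mass is at most $M/2$. Take a smooth function $v_0$ with values in $[0,1]$, equal to $0$ on the smaller disc and to $1$ outside the larger one, with energy at most $C$.

The function

$$v=\min(v_0\circ\Phi,\ v_0\circ\Phi\circ c_X)$$

has the same limits on the two sides of $\mathbf RZ$, so it is Lipschitz on $Z$. By conformal invariance, its energy is at most $C(k+1)$. Moreover $\mathfrak m\{v=0\}\ge M/400$ and $\mathfrak m\{v=1\}\ge M/2$.

Put $\bar v_j=\int v\,d\mathfrak m_j$. The Poincaré inequality gives

$$\sum_j\int|v-\bar v_j|^2\,d\mathfrak m_j\le C(k+1)=o(M).$$

Hence $S_0=\{j:\bar v_j\le\frac13\}$ and $S_1=\{j:\bar v_j\ge\frac23\}$ have at least $M/500$ elements each.

Using cutoff functions in the discs $\Delta_j$, modify $v$ so that it equals $\bar v_j$ on $\frac12\Delta_j$. By the last inequality, its energy remains at most $C(k+1)$. Truncate $3v-1$ to $[0,1]$ and apply the Dirichlet principle. ∎

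We call the discs on which $u$ is constant the *plates*. The flux of $u$ through each regular level equals $\kappa$. Critical points and zeros are counted with multiplicity below.

**Lemma 4.3.** *Fix an integer $Q\ge1$. For large $d$ there are regular values $0<a<b<1$ of $u$, with $b-a\ge1/(3Q)$, and a unit linear form $z$ such that:*

- *the set $N=\{a\le u\le b\}$ contains at most $Cd^n/Q$ critical points of $u$ and at most $Cd^{n-1}/Q$ zeros of $z$;*
- *$|z|\ge d^{-n-2}$ on $\partial N$.*

*The constant $C$ is independent of $Q$.*

*Proof.* Off the plates, $u$ has $2g-2+|S_0|+|S_1|\le Cd^n$ critical points. The area of $Z$ is at most $Cd^{n-1}$. One of the sets $\{i/Q<u<(i+1)/Q\}$ therefore has at most $Cd^n/Q$ critical points and area at most $Cd^{n-1}/Q$.

By the coarea formula, the integral of the lengths of the levels is at most $(\kappa\operatorname{Area}Z)^{1/2}\le Cd^n$. Choose regular values $a$ and $b$, in the first and last thirds of the interval, whose levels have length at most $d^{n+1}$.

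Every component of the complement of a regular level contains a plate, so such a level has at most $g+M$ circles. Thus, for $\delta=d^{-n-2}$, the set $\partial N$ is covered by $Cd^{n+1}/\delta$ balls of radius $\delta$.

Choose $z$ uniformly at random. On each ball, the probability that $|z|<\delta$ somewhere is at most $C\delta^2$. So $|z|\ge\delta$ on $\partial N$ with probability $1-O(1/d)$. By Crofton's formula, the expected number of zeros in $N$ is $C\operatorname{Area}N$. Markov's inequality completes the proof. ∎

### 4.2. Holomorphic functions that are small on a level

**Lemma 4.4.** *Let $\Sigma$ be a compact connected Riemann surface with non-empty analytic boundary, and let $h\ge1$. Let $\phi$ be a harmonic function equal to $h$ or $-h$ on each boundary circle, with flux $\mathcal F$ through $\{\phi=h\}$.*

*There is an effective divisor in the interior of $\Sigma$, of degree at most $\mathcal F/\pi+2b_1(\Sigma)$, such that every holomorphic function $f$ vanishing on it satisfies*

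$$|f|\le4e^{-h}\max_{\partial\Sigma}|f|\quad\text{on }\{\phi=0\}.$$

*Proof.* The double of $\Sigma$ has genus $b_1(\Sigma)$. Let $\jmath$ be its reflection. Glue the trivial line bundles on the two halves by the locally constant function $e^{2\phi}|_{\partial\Sigma}$. The resulting bundle has degree zero. By Riemann–Roch, it has a non-zero meromorphic section with at most $b_1(\Sigma)$ poles and as many zeros.

This section is a pair $(\xi,\xi')$ of meromorphic functions on the two halves, with $\xi=e^{2\phi}\xi'$ on $\partial\Sigma$. The meromorphic function $F=\xi/\overline{\xi'\circ\jmath}$ on $\Sigma$ has modulus $e^{2\phi}$ on the boundary. It has at most $2b_1(\Sigma)$ zeros and poles in total. Consequently

$$\log|F|=2\phi-G_0+G_\infty,$$

where $G_0,G_\infty\ge0$ are the sums of the Green functions at its zeros and at its poles.

The winding number of $1+F$ is zero on $\{\phi=-h\}$. On $\{\phi=h\}$ it equals that of $F$, which is at most $\mathcal F/\pi$ plus the number of zeros of $F$. By the argument principle, the divisor of zeros of $1+F$ has the required degree.

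If $f$ vanishes on this divisor, then

$$\Psi=\log|f|-\log|1+F|+\phi+G_\infty$$

is subharmonic. On the boundary, and hence everywhere, $e^\Psi\le2e^{-h}\max_{\partial\Sigma}|f|$. On $\{\phi=0\}$ we have $|1+F|\le2e^{G_\infty}$, so $|f|\le2e^\Psi$. ∎

### 4.3. Proof of Proposition 4.1

Let $A$ be as in Proposition 3.4, and let $N$ and $z$ be as in Lemma 4.3. Put $\Gamma=\{u=(a+b)/2\}$. We shall find a large subspace $W'\subset W$ such that

$$|\sigma t|<e^{-AT}\ \text{ on }\Gamma\qquad\text{for all }t\in W'\text{ with }\|t\|\le1.\tag{4.2}$$

By the maximum principle, each component of $N$ has boundary on both levels $a$ and $b$. Its first Betti number is one more than its number of critical points. Call a component *thin* if it contains no critical point of $u$ and no zero of $z$, and if the flux through it is at most $1/(2AQT)$.

*Thin components.* Using $u$ and its conjugate, we identify a thin component with an annulus $\{R^{-1}\le|\zeta|\le R\}$. Here $\log R=\pi(b-a)/\text{flux}\ge2AT$, and $\Gamma$ corresponds to the unit circle. The affine coordinates of the chart $\{z\ne0\}$ are holomorphic on the annulus and bounded by $d^{n+2}$. Their Laurent expansions show that the unit circle has diameter at most $e^{-(2A-1)T}$ in $X$.

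Suppose that $|\sigma|\ge e^{-AT}$ somewhere on this circle. By Lemma 3.1(2), the circle bounds a disc in $Z$ of diameter at most $4e^{-(2A-1)T}$. Since $u$ is constant on its boundary, this disc contains a plate. But the plates have diameter at least $\frac12e^{-13T}$, a contradiction. So (4.2) holds on thin components for every $t\in W$ with $\|t\|\le1$.

*The other components.* Let $N'$ be their union. The fluxes add up to $\kappa$, so

$$b_1(N')\le Cd^n/Q+2AQT\kappa .$$

First require that $t/z^\ell$ be holomorphic on $N'$. This imposes at most $Cd^n/Q$ linear conditions. For $\|t\|\le1$ we have $|t/z^\ell|\le e^{(n+2)T}$ on $\partial N'$, because $\ell\log d\le T$.

Next apply Lemma 4.4 to each component of $N'$, with

$$h=(A+n+3)T,\qquad\phi=h\,\frac{2u-a-b}{b-a}.$$

Require that $t/z^\ell$ vanish on the resulting divisors. Since $|\sigma t|\le|t/z^\ell|$, the subspace $W'$ so defined satisfies (4.2). Its codimension is at most

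$$Cd^n/Q+CQT(k+1).$$

Fix $Q$ so that the first term is less than $M/1000$. Suppose, for a contradiction, that $(k+1)T\le c_1d^n$, with $c_1$ so small that the second term is also less than $M/1000$.

*Conclusion.* Let $i\in\{0,1\}$. The sections vanishing at all $x_j$ with $j\notin S_i$ form a space of dimension at least $M/500$. This space therefore contains some $t^{(i)}\in W'$ of norm one. Put $\tau=\sigma\,(t^{(0)}+t^{(1)})/2$.

By (4.1), we have $|\tau|\ge e^{-10T}$ at a point $x_j$ with $j\in S_0$, and at a point $x_{j'}$ with $j'\in S_1$. By Proposition 3.4, these points lie in one connected component of $Z\cap\{|\tau|\ge e^{-AT}\}$. As $u(x_j)=0$ and $u(x_{j'})=1$, this component meets $\Gamma$. This contradicts (4.2). ∎

## 5. A quantitative construction of maximal curves

In this section $X=\mathbf P^n$, and constants depend only on $n$.

**Proposition 5.1.** *Let $d\ge2$ be a power of two. There are real forms $P=(P_1,\dots,P_m)$ of degree $d$, with $\|P\|\le e^{Cd^n}$, such that every real transverse section $s$ with $\|s-P\|\le e^{-Cd^n}$ defines a maximal curve.*

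### 5.1. Curves with four marked arcs

Consider real forms $P=(P_1,\dots,P_m)$ on $\mathbf R^{n+1}$, and two pairs of real forms $I=(I_0,I_1)$ and $J=(J_0,J_1)$. The two members of each pair have the same degree. Put

$$x=I_0/I_1,\qquad y=J_0/J_1,\qquad D=\prod_i\deg P_i,$$

and define $g$ by $2g-2=D(\sum_i\deg P_i-n-1)$.

**Definition 5.2.** These forms, together with numbers $R_x,R_y\ge10$ and $K\ge1$, are a *marked system* if the following holds for some compact set $U=-U$ that is an open subset of $\{p\in S^n:|P(p)|\le1/K\}$.

**(M1)** On $U$ we have $1/R_x\le|I|\le R_x$ and $1/R_y\le|J|\le R_y$. The subsets $U_x=\{|x|\notin(1/R_x,R_x)\}$ and $U_y=\{|y|\notin(1/R_y,R_y)\}$ of $U$ are disjoint.

**(M2)** Every linear relation $\lambda\cdot dP+\mu\cdot dI+\nu\cdot dJ=0$ in $(\mathbf R^{n+1})^*$, at a point of $U$, satisfies $|\lambda|\le K(|\mu|+|\nu|)$. On $U_x$ it satisfies $|\lambda|+|\mu|\le K|\nu|$. On $U_y$ it satisfies $|\lambda|+|\nu|\le K|\mu|$.

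**(M3)** The curve $Y=(U\cap\{P=0\})/\pm1$ has $g+1$ components. One of them contains four disjoint arcs which, in cyclic order, contain all the points of $Y$ where

$$|x|\le1/R_x,\qquad|y|\le1/R_y,\qquad|x|\ge R_x,\qquad|y|\ge R_y.$$

On $Y$, the function $x$ has $D\deg I$ zeros and as many poles. The function $y$ has $D\deg J$ zeros and as many poles.

By (M2), the curve $Y$ is smooth and $x$ has no critical point on $Y\cap U_x$. Hence $x$ is a covering of degree $D\deg I$ over each of its two marked intervals in $\mathbf{RP}^1$, and similarly for $y$. The definition is symmetric in $I$ and $J$. One may always increase $K$, shrinking $U$ accordingly.

We shall use the Möbius map $\varphi_\delta(\zeta)=(\zeta-\delta)/(1-\delta\zeta)$ for small $\delta>0$. It satisfies

$$\varphi_\delta(1/\zeta)=1/\varphi_\delta(\zeta),\qquad|\varphi_\delta(\zeta)|\le\delta/2\ \Longrightarrow\ \delta/2\le\zeta\le3\delta/2.\tag{5.1}$$

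### 5.2. Squaring and doubling

In the next two lemmas we start from a marked system and write $R=R_x$. We put $K'=KR^{C_0}$, for a large constant $C_0$. Data that are not mentioned stay unchanged.

**Lemma 5.3 (Squaring).** *Let $\delta=1/(4R^2)$. Replacing $I,R_x,K$ by*

$$I'=(I_0^2-\delta I_1^2,\ I_1^2-\delta I_0^2),\qquad R'=8R^2,\qquad K'$$

*gives a marked system.*

*Proof.* We have $|I|^2/2\le|I'|\le2|I|^2$ and $x'=\varphi_\delta(x^2)$. By (5.1), the condition $|x'|\le1/R'$ implies $|x|\le1/R$, and $|x'|\ge R'$ implies $|x|\ge R$. The zeros and poles of $x'$ are given by $x=\pm\delta^{1/2}$ and $x=\pm\delta^{-1/2}$. This proves (M1) and (M3).

We have $\mu'\cdot dI'=\mu\cdot dI$, where

$$\mu=\big(2I_0(\mu_0'-\delta\mu_1'),\ 2I_1(\mu_1'-\delta\mu_0')\big).$$

Thus $|\mu|\le R^C|\mu'|$. On $U_{x'}$, both $|I_0|$ and $|I_1|$ are at least $R^{-C}$ by (5.1), so $|\mu'|\le R^C|\mu|$ there. This gives (M2). ∎

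**Lemma 5.4 (Doubling).** *Suppose that $\deg P_1=\deg I=q$. Put*

$$a=\frac1{4R},\qquad\delta=\frac{a^2}{8R^2},\qquad\eta=\frac1{KR^{10}},\qquad w=\frac{P_1}\eta,\qquad F_\pm=I_0\pm w.$$

*Replacing $P_1,I,R_x,K$ by*

$$P_1'=w^2-I_0^2+a^2I_1^2,\qquad I'=(F_+-\delta F_-,\ F_--\delta F_+),\qquad R'=2/\delta=256R^4,\qquad K'$$

*gives a marked system.*

*Proof.* We first treat $w$ as an independent variable. Consider the points $(p,w)\in U\times\mathbf R$ where $|P_1'|\le1/K'$.

*Sizes.* At these points, $|I_0|\ge1/(5R^2)$ and $|w|\le2R$. Hence $1/R'\le|I'|\le R'$.

We have $x'=\varphi_\delta(F_+/F_-)$. If $|x'|\notin(1/R',R')$, then (5.1) gives $\delta I_0^2\le F_+F_-\le6\delta I_0^2$. Since $a^2I_1^2=F_+F_-+P_1'$, we then have

$$|x|>R,\qquad|I_1|\ge R^{-C}.\tag{5.2}$$

Now set $w=P_1/\eta$ and $U'=U\cap\{|P'|\le1/K'\}$. On $U'$ we have $|P_1|\le2\eta R$, so $|P|<1/K$. Thus $U'$ lies in the interior of $U$ and is open in $\{|P'|\le1/K'\}$. The estimates above prove (M1).

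*Relations.* Let $w$ be independent again, and let $\theta\in[0,\eta]$. Consider a relation

$$\lambda_0\,dP_1'+\lambda_1\,d(P_1-\theta w)+\sum_{i\ge2}\lambda_i\,dP_i+\mu'\cdot dI'+\nu\cdot dJ=0.$$

Write $\mu'\cdot dI'=\alpha\,dI_0+\beta\,dw$, so that $|(\alpha,\beta)|$ is comparable to $|\mu'|$. Put $\lambda=(\lambda_1,\dots,\lambda_m)$. The relation splits into

$$2\lambda_0w+\beta=\theta\lambda_1,\qquad\lambda\cdot dP+\mu\cdot dI+\nu\cdot dJ=0,$$

where $\mu=(\alpha-2\lambda_0I_0,\ 2a^2\lambda_0I_1)$.

Suppose first that $|x|\le1/R$ or that $|x'|\notin(1/R',R')$. Then $p\in U_x$ and $|I_1|\ge R^{-C}$, by (M1) or (5.2). From $|\lambda|+|\mu|\le K|\nu|$ we bound $\lambda_0$, then $\alpha$ and $\beta$. This gives

$$|\lambda_0|+|\lambda|+|\mu'|\le KR^C|\nu|.$$

Suppose next that $|x|>1/R$. Then $|w|\ge1/(6R^2)$, and

$$2|\lambda_0w|\le|\beta|+R^{-10}\big(|\alpha|+2R|\lambda_0|+|\nu|\big).$$

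It follows that $|\lambda_0|+|\mu|\le R^C(|\mu'|+|\nu|)$, and hence

$$|\lambda_0|+|\lambda|\le KR^C(|\mu'|+|\nu|).$$

On $U_y$ we are in this second case and $|\lambda_1|\le K|\mu|$, so the term $|\nu|$ can be dropped. There we get $|\lambda_0|+|\lambda|+|\nu|\le KR^C|\mu'|$. Taking $\theta=\eta$ proves (M2).

*Topology.* Let $Y_\theta$ be the set

$$\{P_1=\theta w,\ P_1'=P_2=\dots=P_m=0\}\subset U\times\mathbf R,$$

divided by the involution $(p,w)\mapsto(-p,(-1)^qw)$. It is compact and lies over the interior of $U$. By the estimates on relations, the $Y_\theta$ form a smooth family of curves, on which $x'$ and $y$ have no critical point over their marked intervals. The preimages of these four intervals stay disjoint. By Ehresmann's theorem, it suffices to verify (M3) for $\theta=0$.

On $Y_0$ we have $(w/I_0)^2=1-a^2/x^2$. Thus $Y_0$ is the double of $Y\cap\{|x|\ge a\}$, and its two sheets are distinguished by the sign of $w/I_0$.

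The set $\{|x|<a\}$ consists of $Dq$ segments in the first marked arc. Removing them cuts the marked component into $Dq$ segments, and each of these doubles to a circle. Each of the other $g$ components gives two circles. So $Y_0$ has $2g+Dq$ components. This equals $g'+1$, because $2g'-2=2(2g-2)+2Dq$.

One of the segments contains the second, third and fourth arcs. On its double we meet, in cyclic order,

- both lifts of the second arc,
- one lift of the third arc,
- both lifts of the fourth arc,
- the other lift of the third arc.

The ratio $F_+/F_-$ is less than $1$ on one sheet and greater than $1$ on the other. By (5.2), the sets $\{|x'|\le1/R'\}$ and $\{|x'|\ge R'\}$ therefore lie in different lifts of the third arc. This provides the four new arcs.

Finally, the zeros and the poles of $x'$ are given, on their respective sheets, by $a^2/x^2=4\delta/(1+\delta)^2$. Both solutions satisfy $|x|>R$, so there are $2Dq$ zeros and $2Dq$ poles. The zeros and poles of $y$ are also doubled. This proves (M3). ∎

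### 5.3. Proof of Proposition 5.1

Start from the marked line

$$P_i=X_{i+1},\qquad I=(X_0,X_1),\qquad J=(X_0-X_1,\ X_0+X_1),$$

with $R_x=R_y=10$ and $K=10n$.

At the start of round $j\ge1$, all the forms have degree $2^{j-1}$. In this round we double $P_1,\dots,P_m$ in turn, and then square $I$ and $J$. The doublings use $I$ and $J$ *alternately*, and the alternation continues from one round to the next.

A squaring of $I$ multiplies $\log(8R_x)$ by $2$. A doubling that uses $I$ multiplies it by at most $4$. After $j$ rounds, each pair has undergone $j$ squarings and at most $(mj+1)/2$ doublings. Hence

$$\log R_x,\ \log R_y\le C\,2^j\,2^{mj}=C\,2^{nj}.$$

Summing a geometric series gives the same bound for $\log K$, and for $\log(1/\eta)$ in round $j$.

Suppose that all the current forms $F$ satisfy $\|F\|\le e^{h\deg F}$. An operation in round $j$ increases $h$ by at most $C2^{nj}/2^{j-1}$. When the degree reaches $d$, we therefore have $h\le Cd^{n-1}$. Thus $\|P\|$, $R_x$ and $K$ are all at most $e^{Cd^n}$.

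It remains to prove stability. The map $\Pi=P/|I|$ is even and homogeneous of degree zero. If $\lambda\cdot d\Pi=0$ at a point of $U$, then $\lambda\cdot dP=(\lambda\cdot\Pi)\,d|I|$, and (M2) gives $|\lambda|\le K|\Pi|\,|\lambda|$. So $\Pi$ is a submersion where $|\Pi|<1/K$.

Put $b=1/(2KR_x)$. The compact set $U\cap\{|\Pi|\le b\}$ lies in the interior of $U$. Its image in $\mathbf{RP}^n$ is therefore a trivial bundle, with fibre $Y$, over the ball of radius $b$. It has $g+1$ components.

If $\|s-P\|<b/R_x$, then $|s/|I|-\Pi|<b$ on this set. So $s$ has no zero on its boundary. By Brouwer's theorem, it has a zero in each component. Thus $b_0(\mathbf RZ_s)\ge g+1$. ∎

## 6. Proof of the main results

*Proof of Theorem 1.1.* Put $T=c_1d^n/(k+1)$. If $c$ is small, then $d\log d\le T\le d^n$. By Proposition 4.1, no section of defect at most $k$ is $T$-regular. Proposition 2.3 gives the result. ∎

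*Proof of Theorem 1.2.* The upper bound is Theorem 1.1 with $k=0$.

For the lower bound, rescale the section of Proposition 5.1 and use (2.1). We obtain an $L^2$-ball of radius $e^{-Cd^n}$, centred at a unit vector, in which almost every section defines a maximal curve. The dimension of the space is $O(d^n)$, so this ball has Gaussian measure at least $e^{-C'd^{2n}}$. ∎

*Proof of Theorem 1.3.* For (1), take $T=c_1d^n/(k+1)$. The section $s/\|s\|$ is not $T$-regular by Proposition 4.1. The choice $\sigma=1$ in Definition 2.1 gives the claim.

For (2), let $h\ge d\log d$ be such that all coefficients have absolute value at most $e^h$. Let $(F_\alpha)$ consist of the forms $s_i$ and the maximal minors of their Jacobian matrix. These forms have degree at most $nd$ and no common zero. By Macaulay's theorem, they generate all forms of degree $r=n(n+1)d$.

In monomial bases, the surjection $(a_\alpha)\mapsto\sum a_\alpha F_\alpha$ onto forms of degree $r$ is an integer matrix. It has rank $O(d^n)$ and norm at most $e^{Ch}$. The product of its singular values is at least $1$. Hence, for any $B>0$, at most $Cd^n/B$ of them are smaller than $e^{-Bh}$.

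Put $\ell=\lfloor\varepsilon d\rfloor$ and take $B$ to be a large constant. By counting dimensions, there is a form $\sigma$ of degree $\ell$ and norm one such that all the forms $\sigma X_i^{r-\ell}$ are orthogonal to the singular vectors of these small singular values. Therefore

$$\sigma X_i^{r-\ell}=\sum_\alpha a_{i\alpha}F_\alpha,\qquad\|a_{i\alpha}\|\le e^{Ch}.$$

Euler's identity gives $|F_\alpha|\le e^{Ch}\rho_s$ on $\mathbf P^n$. So $s/\|s\|$ is $Ch$-regular, and Proposition 4.1 yields $h\ge c'd^n/(k+1)$.

If $c$ is small, this lower bound exceeds $d\log d$. It therefore applies to the logarithm of the largest coefficient. ∎
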